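\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\mz}{\mathbb Z}
\newcommand{\mr}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\sym}{\mathrm{sym}^2}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Symmetric-square $L$-functions in short intervals]{Symmetric-square $L$-functions in spectral intervals of length $T^{2/7}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Lindel\"of-on-average bound for the second moment of $L(\sym u_j,1/2+iU)$ over Hecke--Maass cusp forms with $T<t_j<T+\Delta$, whenever $T^{4/5}\le U\le(2-\delta)T$ and $\Delta\ge U^{3/7}T^{-1/7}$. For $U$ of size $T$ the interval has length $T^{2/7}$, compared with $T^{1/3}$ in the work of Khan and Young. It follows that throughout this range of $U$ the $L$-function is bounded by its analytic conductor to the power $3/14+\eps$. The proof writes the off-diagonal terms by means of a sum of operators indexed by a planar lattice, and finds cancellation in that sum.
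\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Let $u_j$ run over the Hecke--Maass cusp forms for $SL_2(\mz)$, with Laplace eigenvalues $1/4+t_j^2$. For $1\le U\le(2-\delta)t_j$, the analytic conductor of $L(\sym u_j,1/2+iU)$ has size $t_j^2U$, so the convexity bound is $(t_j^2U)^{1/4+\eps}$. The Lindel\"of hypothesis predicts that
\begin{equation}\label{eq:goal}
\mathcal M:=\sum_{T<t_j<T+\Delta}|L(\sym u_j,1/2+iU)|^2\ll\Delta T^{1+\eps}
\end{equation}
for $\Delta$ as small as $1$. Each reduction of the admissible $\Delta$ improves the resulting bound for an individual $L$-value.

At the central point, the level-aspect analogue of \eqref{eq:goal} is due to Iwaniec and Michel \cite{IM}, and Lam \cite{La} treated weights in intervals of length $T^{1/3+\eps}$. Khan and Young \cite{KY} proved \eqref{eq:goal} for $U\ll T^\eps$ and $\Delta\ge T^{1/5+\eps}$. A second proof was given by Frolenkov \cite{F}, and related short-interval results appear in \cite{BF2,WWZ}.

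We are concerned with large $U$. Here Khan and Young \cite[Theorem 1.1]{KY} obtained \eqref{eq:goal} for $\Delta\ge T^{1+\eps}U^{-2/3}$ and $U\le(2-\delta)T$. They deduced the bound $t_j^{1+\eps}U^{-1/3}$, which is subconvex once $U$ exceeds $t_j^{6/7}$ by a power. Balkanova and Frolenkov \cite{BF1} then proved \eqref{eq:goal} for
\begin{equation}\label{eq:BF}
\Delta\ge T^\eps\max\big(T/U,\ U^{2/3}T^{-1/3}\big),\qquad U\ll T^{6/7-\eps}.
\end{equation}
Both arguments arrive at a second moment of quadratic Dirichlet $L$-functions with an oscillating weight, and estimate it in absolute value by Heath-Brown's large sieve \cite{HB}. This last step is the source of the term $U^{2/3}T^{-1/3}$ in \eqref{eq:BF}, and of the limit $\Delta=T^{1/3}$ when $U\asymp T$. For a different family, in which $u_j$ is held fixed and a $GL_2$ twist varies, see Humphries and Khan \cite{HK}.

\subsection{Main results}
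We go below $U^{2/3}T^{-1/3}$ in the whole range where it is the larger term in \eqref{eq:BF}.

\begin{theorem}\label{thm:main}
Fix $0<\delta<1$. If $T^{4/5}\le U\le(2-\delta)T$ and $1\le\Delta\le T^{1-\eps}$, then
\[
\sum_{T<t_j<T+\Delta}|L(\sym u_j,1/2+iU)|^2\ll_{\delta,\eps}T^\eps\big(\Delta T+(T^2U)^{3/7}\big).
\]
In particular, \eqref{eq:goal} holds for $\Delta\ge U^{3/7}T^{-1/7}$.
\end{theorem}

\begin{corollary}
For $t_j^{4/5}\le U\le(2-\delta)t_j$ we have
\[
L(\sym u_j,1/2+iU)\ll_{\delta,\eps}(t_j^2U)^{3/14+\eps}.
\]
\end{corollary}
\begin{proof}
Take $\Delta=1$ and $T=t_j-1/2$, with $\delta/2$ in place of $\delta$, and keep one term.
\end{proof}

For example, $L(\sym u_j,1/2+it_j)\ll t_j^{9/14+\eps}$, where \cite{KY} has the exponent $2/3$. The table lists the limiting exponents of $T$ in the admissible $\Delta$.
\[
\begin{array}{l|ccc}
 & U=T^{4/5} & U=T^{6/7} & U=T\\ \hline
\text{Khan--Young} & 7/15 & 3/7 & 1/3\\
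\text{Balkanova--Frolenkov} & 1/5 & 5/21 & \text{not covered}\\
\text{Theorem \ref{thm:main}} & 1/5 & 11/49 & 2/7
\end{array}
\]
The theorem falls well short of the conjectured range $\Delta\ge1$, and it says nothing about $U<T^{4/5}$.

\subsection{Overview}
Suppose for this sketch that $U=T$. We follow \cite{KY} through the Kuznetsov formula and the first two Poisson summations. The result is a sum of quadratic Gauss sums over three variables $k,\ell,c$.

At that point we write $k,\ell,c$ as the determinants $v\wedge w$, $v\wedge w'$, $w\wedge w'$ of three integer vectors. Since the theta multiplier is a cocycle, the Gauss sum splits as a function of $w$ times a function of $w'$. The sum becomes an average, over lattices, of matrix coefficients of $\sum_v\cK_v$. Each $\cK_v$ is an operator of norm $O(1)$ on a principal series representation of $SL_2(\mr)$, and $v$ runs over about $A^2=T/\Delta^2$ lattice points. We need
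\[
\Big\|\sum_v\cK_v\Big\|\ll T^\eps(T/\Delta)^{1/2}.
\]
The triangle inequality gives $A^2$, and hence $\Delta\ge T^{1/3}$ again. We prove the bound $A^{5/3}T^\eps$, which gives $\Delta\ge T^{2/7}$.

To do so we use van der Corput differencing, which leads to the operators $\cK_v^*\cK_{v'}$ with $v-v'$ short. Locally these behave like translations of phase space. For fixed $v-v'$, the translation depends mainly on the direction of $v+v'$, so it lies near a curve. We count the crossings of these curves as in C\'ordoba's $L^2$ argument for the Kakeya problem \cite{C}, and obtain a bound for a local Hilbert--Schmidt norm.

The sums over $w$ and $w'$ are incomplete Eisenstein series of weight $1/2$, and the quadratic large sieve is used to control their size. The link between such series and moments of quadratic $L$-functions is studied in \cite{PRR} and used in \cite{BF1,F}. Our use of the line model is in the spirit of \cite{BR,BJN}.

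\subsection{Notational conventions}
The letter $\eps$ denotes a small positive number which may change from line to line. Implied constants may depend on $\eps$ and $\delta$, and $o(1)$ refers to $T\to\infty$. A quantity is \emph{negligible} if it is smaller than every fixed power of $T^{-1}$. As in \cite{KPY}, a function supported on $x\asymp X$ is \emph{$Z$-inert} if its $n$-th derivative is $O_n((Z/X)^n)$, and \emph{inert} means $1$-inert. We use integration by parts and stationary phase as in \cite{BKY,KPY}. We put $e(x)=e^{2\pi ix}$ and $\widehat f(r)=\int f(x)e(-rx)\,dx$. Vectors are rows, and $v\wedge w=v_1w_2-v_2w_1$. References to \cite{KY} follow the arXiv version.

\section{The theta multiplier and the quadratic large sieve}

Let $G=SL_2(\mr)$ and $\Gamma=\Gamma_0(16)$, and let $\mathcal W$ be the set of bottom rows of elements of $\Gamma$. For $g\in G$, let $Y=Y(g)$ be the imaginary part of the point in the standard fundamental domain for $SL_2(\mz)$ that is equivalent to $gi$. The lattice $\mz^2g$ has successive minima $\asymp Y^{-1/2}$ and $\asymp Y^{1/2}$. The set of $g\in\Gamma\backslash G$ with $Y(g)\ge Y_0$ has measure $O(1/Y_0)$.

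Let $\theta(z)=\sum_{n\in\mz}e(n^2z)$, and let $j(g,z)$ be the usual automorphy factor. Suppose $w\in\mathcal W$ and $wg=y(u,1)$ with $y>0$. Choose $\gamma\in\Gamma$ with bottom row $w$ and define, with principal branches,
\[
\kappa(w,g)=\frac{\theta(\gamma gi)}{\theta(gi)}\cdot\frac{j(g,i)^{1/2}}{(y(1+iu))^{1/2}}.
\]
This does not depend on the choice of $\gamma$. Since $j(\gamma g,i)=y(1+iu)$, it is a fourth root of unity. Put $\kappa(w,g)=0$ for $w\in\mz^2\setminus\mathcal W$, and write $\mathcal G(d/c)=\sum_{x\bmod c}e(dx^2/c)$.

\begin{lemma}\label{lem:theta}
The following hold whenever the values of $\kappa$ involved are defined.

(i) If $w=(c,d)\gamma\in\mathcal W$ and $w'=(0,1)\gamma$, with $\gamma\in\Gamma$ and $c>0$, then
\[
\mathcal G(-d/c)=(1-i)\sqrt c\ \overline{\kappa(w,g)}\,\kappa(w',g).
\]

(ii) Fix $g$ and $\gamma_0\in SL_2(\mz)$. For $k=2^ek_o>0$ with $k_o$ odd,
\[
\kappa((k,d)\gamma_0,g)=\Big(\frac d{k_o}\Big)\Upsilon_e(d,k_o),
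\]
where $|\Upsilon_e|\le1$ and $\Upsilon_e$ has period $48$ in both variables.
\end{lemma}
\begin{proof}
(i) The ratio $\kappa(w',g)/\kappa(w,g)$ is unchanged by $(w,w',g)\mapsto(w\gamma^{-1},w'\gamma^{-1},\gamma g)$. We may therefore assume $\gamma=1$ and $d>0$. The ratio is continuous on the connected set of $g$ where it is defined, so it is constant there. At $g=1$ it equals $\epsilon_d(\frac cd)$ by the transformation law of $\theta$, where $\epsilon_d=1$ or $i$ according as $d\equiv1$ or $3\pmod4$. Finally $\mathcal G(d/c)=(1+i)\epsilon_d^{-1}(\frac cd)\sqrt c$ for $4\mid c$.

(ii) Let $\gamma_1\in SL_2(\mz)$ have bottom row $(k,d)$. The multiplier of Dedekind's eta function at $\gamma_1$ is $(\frac dk)$ for odd $k$, and $(\frac k{|d|})$ for even $k$, times a function of $\gamma_1$ modulo $24$ \cite[Chapter 4]{Kn}. The quotient of $\theta$ by the eta function is invariant under $\Gamma(24)$. Put $z=\gamma_0gi$. By quadratic reciprocity, $\theta(\gamma_1z)(kz+d)^{-1/2}$ is $(\frac d{k_o})$ times a function of $e$, $k_o\bmod4$ and $\gamma_1\bmod24$. This function does not depend on the top row of $\gamma_1$, because $\theta$ has period $1$. The ratio of $(kz+d)^{1/2}$ to $(y(1+iu))^{1/2}$ is constant on the convex set $k>0$, $y>0$. Apart from coprimality, the condition $(k,d)\gamma_0\in\mathcal W$ is a congruence modulo $16$. The claim follows.
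\end{proof}

We use the following standard consequence of Heath-Brown's inequality \cite{HB} and the approximate functional equation; see \cite[Section 3]{KY} and \cite[Theorem 2.9]{PRR}. If $\psi$ is a character modulo $48$, $\mathrm{Re}\,s\ge1/2$ and $|\mathrm{Im}\,s|\ge1$, then
\begin{equation}\label{eq:HB}
\sum_{0<|q|\le Q}\big|L\big(s,\psi\cdot(\tfrac q\cdot)\big)\big|^2\ll(Q|s|)^\eps\big(Q+(Q|s|)^{1/2}\big).
\end{equation}

\begin{lemma}\label{lem:mass}
Let $U$ be as in Theorem \ref{thm:main} and $T^\eps\le W\le T^\eps U$. Let $\omega$ be $T^\eps$-inert and supported on $y\asymp W$. Let $f\in C_c^\infty(-1,1)$ satisfy $\|f^{(n)}\|_2\ll_n(T^\eps U)^n$ for all $n\ge0$. Then
\[
\sum_{w\in\mathcal W,\ wg=y(u,1)}\overline{\kappa(w,g)}\,\omega(y)y^{iU}f(u)\ll T^\eps WU^{1/2}Y^{1/4},
\]
and the sum is empty unless $Y\ll W^2$.
\end{lemma}
\begin{proof}
Choose $\gamma_0\in SL_2(\mz)$ and a rotation $\mathsf r$ with
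\[
\gamma_0g=\begin{pmatrix}Y^{1/2}&xY^{-1/2}\\0&Y^{-1/2}\end{pmatrix}\mathsf r,
\]
and write $w=(k,d)\gamma_0$. Since $|wg|\asymp W$ is large, $k\ne0$. We may suppose $k>0$, as $\gamma_0$ can be replaced by $-\gamma_0$. Then $wg=kY^{1/2}(1,\tau)\mathsf r$ with $\tau=(x+d/k)/Y$. Write $(1,\tau)\mathsf r=y_\tau(u_\tau,1)$. The function $y_\tau$ is affine in $\tau$, we have $|du_\tau/d\tau|=y_\tau^{-2}$, and $y_\tau\asymp1+|\tau|$ on the support.

Localize smoothly to $1+|\tau|\asymp V$. Then $k\asymp K_1:=W/(VY^{1/2})$, so $VY^{1/2}\ll W$, which gives the last assertion. Separate $k$ from $\tau$ in $\omega$ by Mellin inversion. This replaces $U$ by some $U'=U+O(T^\eps)$. Let $f_1(\tau)$ be $y_\tau^{iU'}f(u_\tau)$ times the cutoff. Since $\tau y_\tau'/y_\tau=1+O(1/V)$ and $V\ll T^\eps U$,
\begin{equation}\label{eq:f1}
\|f_1^{(n)}\|_2\ll V(T^\eps U/V)^n,\qquad\|\tau f_1'-iU'f_1\|_2\ll T^\eps U.
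\end{equation}
By Lemma \ref{lem:theta}(ii) and Poisson summation in $d$ modulo $48k$, it remains to bound
\begin{equation}\label{eq:fourier}
Y\sum_{q\in\mz}b(q)e(qx/48)\widehat{f_1}(qY/48),\qquad b(q)=\sum_k\omega_1(k)k^{iU'}\mathfrak g(q,k).
\end{equation}
Here $\omega_1$ is inert and supported on $k\asymp K_1$, and
\[
\mathfrak g(q,k)=\frac1{48}\sum_{d\bmod48k}\Big(\frac d{k_o}\Big)\overline{\Upsilon_e(d,k_o)}\,e\Big(\frac{qd}{48k}\Big).
\]

Write $k=k_1k_2$, where $k_1$ is the product of the primes $p\ge5$ with $p\,\|\,k$. The Chinese remainder theorem and quadratic reciprocity give $\mathfrak g(q,k)=k_1^{1/2}(\frac q{k_1})\mathfrak g_2$, where $\mathfrak g_2$ depends on $k_1$ only modulo $48$. Moreover $\mathfrak g_2\ll k_2^{1/2}(q,k_2)^{1/2}$. For $p\ge5$ this is the usual evaluation of Gauss sums to prime power moduli. At $2$ and $3$ the summand has period $48$ apart from the exponential, so the sum vanishes unless the corresponding part of $k_2$ divides $q$.

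There are $O(X^{1/2})$ possible values $k_2\le X$. Hence $b(0)\ll K_1^{3/2}$. For $q\ne0$ it follows that $\sum_k\mathfrak g(q,k)k^{-1/2-s}$ continues to $\mathrm{Re}\,s\ge1/2+\eps$, with at most a pole at $s=1$. It is bounded there by $|q|^\eps\sum_{\psi\bmod48}|L(s,\psi\cdot(\frac q\cdot))|$. In the Mellin integral for $b(q)$ only $|\mathrm{Im}\,s+U'|\le T^\eps$ matters, so the pole is negligible. By \eqref{eq:HB},
\begin{equation}\label{eq:bq}
\sum_{0<|q|\le Q}|b(q)|^2\ll T^\eps K_1^2(QU)^{1/2}\qquad(Q\ll T^\eps U).
\end{equation}

The term $q=0$ of \eqref{eq:fourier} is $\ll YK_1^{3/2}V^{3/2}=Y^{1/4}W^{3/2}$, which is acceptable. Now take $|q|Y\asymp R$. By \eqref{eq:f1} we may assume $R\ll T^\eps U/V$. For points $r$ spaced $\gg1$ apart in an interval, the Sobolev--Gallagher inequality gives $\sum_r|\Phi(r)|^2\ll\|\Phi\|_2^2+\|\Phi\|_2\|\Phi'\|_2$, with norms over that interval. Apply it on $|r|\asymp R$ to $\Phi=\widehat{f_1}$ and to $\Phi=|r|^{iU'}\widehat{f_1}$. In the first case $\|\Phi'\|_2\ll V^2$. In the second, $\|r\Phi'\|_2\ll T^\eps U$ by \eqref{eq:f1}. Therefore
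\[
\sum_{|q|Y\asymp R}|\widehat{f_1}(qY/48)|^2\ll T^\eps\min(V^3,UV/R)\le T^\eps V^2(U/R)^{1/2}.
\]
By Cauchy's inequality and \eqref{eq:bq}, these $q$ contribute
\[
\ll T^\eps Y\cdot K_1(RU/Y)^{1/4}\cdot V(U/R)^{1/4}=T^\eps WU^{1/2}Y^{1/4}.\qedhere
\]
\end{proof}

\section{Two auxiliary lemmas}

For a function $\mathfrak s$ of $p=(u,\zeta)\in\mr^2$, let $\Op(\mathfrak s)$ be the operator on $L^2(\mr)$ that sends $e^{iU\zeta u}$ to $\mathfrak s(u,\zeta)e^{iU\zeta u}$. Fix a nonnegative $\omega_0\in C_c^\infty(\mr^2)$ which equals $1$ on the unit disc.

\begin{lemma}\label{lem:local}
Let $U^{-1/2}\ll\nu\ll1$. Suppose $\mathfrak s$ is supported in a fixed compact set and $\partial^\alpha\mathfrak s\ll_\alpha T^2(U\nu)^{|\alpha|}$. Then
\[
\|\Op(\mathfrak s)\|^2\ll T^\eps U\sup_{p_0}\int\omega_0\Big(\frac{p-p_0}\nu\Big)|\mathfrak s(p)|^2\,dp+T^{-100}.
\]
\end{lemma}
\begin{proof}
After a unitary Fourier transform, the operator has kernel $(U/2\pi)^{1/2}\mathfrak s(u,\zeta)e^{iUu\zeta}$. Cut this kernel smoothly into pieces supported on squares of side $T^\eps\nu$. Let $E,E'$ be two pieces whose supports are at distance at least $T^\eps\nu$. If they are separated in $u$, then $E^*E'=0$, and $E'E^*$ is negligible by integration by parts in $\zeta$. If they are separated in $\zeta$, the roles are reversed. By the Cotlar--Stein lemma \cite[Chapter VII]{S}, the norm is at most a constant times the largest norm of a piece, plus a negligible error. Bound that by the Hilbert--Schmidt norm.
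\end{proof}

\begin{lemma}\label{lem:lattice}
Let $1\le A\le T$, and let $\Lambda\subset\mr^2$ be a lattice with both successive minima $\asymp1/A$. Put
\[
r(h,\lambda;\tau)=\#\{z\in\Lambda:\ |z_1|\le h,\ |z_2-\tau z_1|\le\lambda\}.
\]
Let $0<h,\lambda\le T^\eps$ and $0<\ell\ll1$, and suppose $\tau_k=k\ell+O(\ell)$ for $|k|\ll1/\ell$. Then
\[
\ell\sum_kr(h,\lambda;\tau_k)^2\ll T^\eps\big(1+\lambda A+\lambda hA^2+\ell^{1/2}hA\big)^2.
\]
\end{lemma}
\begin{proof}
If the points counted by $r=r(h,\lambda;\tau)$ are not collinear, then $r\ll\lambda hA^2$ by convexity. Otherwise they are multiples of a primitive vector $z$. Suppose in this case that $r$ exceeds a large multiple of $1+\lambda A$. Then $r|z_1|\ll h$ and $r|z_2-\tau z_1|\ll\lambda$, so
\[
|z|\asymp|z_1|\ll h/r,\qquad|\tau-z_2/z_1|\ll\lambda/(r|z|).
\]
For $r$ in a given dyadic range, the number of such $k$ is therefore
\[
\ll\sum_{0<|z|\ll h/r}\Big(1+\frac\lambda{\ell r|z|}\Big)\ll\frac{h^2A^2}{r^2}+\frac{\lambda hA^2}{\ell r^2}.
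\]
Multiply by $\ell r^2$ and sum over the dyadic ranges.
\end{proof}

\section{Start of proof}\label{sec:start}

By positivity it suffices to prove \eqref{eq:goal} when $\Delta\ge U^{3/7}T^{-1/7+\eta}$, for any small fixed $\eta>0$. We take $\eps$ small in terms of $\eta$.

We quote the following from \cite[Sections 6 and 7, and Lemma 9.1]{KY}. Those arguments do not use the lower bound on $U$ imposed in \cite[Theorem 1.1]{KY}. One has
\begin{equation}\label{eq:KY}
\mathcal M\ll\Delta T^{1+\eps}+T^\eps\max_{N,C}|\mathcal S|,\qquad
\mathcal S=\frac{\Delta T}N\sum_{16\mid c}\ \sum_{k,\ell\in\mz}\frac{\mathcal T(k,\ell;c)}{c^3}I(k,\ell,c).
\end{equation}
The maximum is over $1\ll N\ll U^{1/2}T^{1+\eps}$ and $C\gg1$ such that
\[
T^\eps\ll P:=CT^2/N^2\ll T^{1+\eps}/\Delta.
\]
The character sum and the integral are
\begin{align*}
\mathcal T(k,\ell;c)&=\sum_{x,y\bmod c}S(x^2,y^2;c)\,e\Big(\frac{2xy-kx+\ell y}c\Big),\\
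I(k,\ell,c)&=\iiint g_0(\Delta z)e^{-2iTz}\Big(\frac yx\Big)^{iU}e\Big(\frac{kx-\ell y+2xy(\cosh z-1)}c\Big)w_0(x,y,c)\,dx\,dy\,dz,
\end{align*}
where $g_0$ satisfies uniform Schwartz bounds, and $w_0$ is inert and supported on $x,y\asymp N$, $c\asymp C$.

Define
\[
\rho=\frac PU,\qquad A_0=\frac{PU^{1/2}}T,\qquad W=\frac{NU^{1/2}}T=\Big(\frac C\rho\Big)^{1/2},\qquad K=A_0W=\frac{CU}N.
\]
We have $P\le T^{8/7-\eta/2}U^{-3/7}$ and $T^{4/5}\le U\le2T$. Hence
\begin{equation}\label{eq:sizes}
\rho\le T^{-\eta/2},\qquad A_0^2U\ll P^2,\qquad A_0^4\le U,\qquad A_0+A_0^{4/3}P^{1/3}U^{-1/6}\ll P^{1/2},
\end{equation}
and $T^\eps\le W\le T^\eps U$.

\begin{lemma}\label{lem:I}
Put $s=K^2c/(Ck\ell)$. Up to an error whose contribution to $\mathcal S$ is negligible,
\[
e\Big(\frac{k\ell}{4c}\Big)I(k,\ell,c)=\frac{NC^{1/2}}U\Big(\frac k\ell\Big)^{iU}e^{-iPF(s)}\,\mathcal V\Big(\frac kK,\frac\ell K,s\Big).
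\]
Here $\mathcal V$ is inert and supported in a fixed compact subset of $(0,\infty)^3$. The function $F$ is real, and
\begin{equation}\label{eq:F}
F(s)=\frac\beta s\Big(1+\frac{4\pi^2\rho^2}{3s^2}\Big)+O(\rho^4),\qquad\beta=2\pi\Big(1-\frac{U^2}{4T^2}\Big)\asymp1,
\end{equation}
in $C^\infty$ on every fixed compact subset of $(0,\infty)$.
\end{lemma}
\begin{proof}
By \cite[Lemma 9.2]{KY} we may restrict smoothly to $z\asymp P/T$. Since $P=o(U)$, we may apply \cite[Lemma 8.1]{KY} and its proof. They show that the $x,y$-integral is negligible unless $k,\ell\asymp K$. In that range it is an inert function times
\[
\frac{N^2}U\Big(\frac k\ell\Big)^{iU}\exp\Big(iU\Phi_0\Big(\frac{Uc(\cosh z-1)}{\pi k\ell}\Big)\Big),
\]
where $\Phi_0(x)=x-x^3/3+\cdots$ is odd and analytic near $0$. Put $Z=2\pi P/s=2\pi T^2k\ell/(U^2c)$ and $z=Zy/T$. The phase of the remaining integral is
\[
Z\Big(y^2-2y+\frac{Z^2y^4}{12T^2}-\frac{Z^2y^6}{3U^2}+\cdots\Big),
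\]
where the bracket is analytic in $y$, $(Z/T)^2$ and $(Z/U)^2$. It has one critical point, near $y=1$. Stationary phase gives the factor $P^{1/2}/T$ and the phase
\[
-Z\Big(1+\frac{Z^2}{3U^2}-\frac{Z^2}{12T^2}+O(\rho^4)\Big).
\]
Finally, $e(k\ell/4c)=\exp(iZU^2/4T^2)$.
\end{proof}

We evaluate the character sum only partly, as in the first steps of \cite[Lemma 5.3]{KY}. Opening the Kloosterman sum, shifting $x$ and summing over $y$ gives
\[
\mathcal T(k,\ell;c)=c\sumstar_{\substack{d\bmod c\\k\equiv d\ell\,(c)}}\ \sum_{x\bmod c}e\Big(-\frac{dx^2+kx}c\Big).
\]
The inner sum is $0$ for odd $k$, and $e(\overline d(k/2)^2/c)\mathcal G(-d/c)$ for even $k$. If $2\,\|\,k$, the terms $d$ and $d+c/2$ cancel, since $16\mid c$. If $4\mid k$, the exponential equals $e(k\ell/4c)$. After absorbing $(C/c)^{3/2}$ into $\mathcal V$, we find that $\mathcal S=\Delta T(CU)^{-1}\Sigma$ up to a negligible error, where
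\[
\Sigma=\sum_{16\mid c}\ \sumstar_{d\bmod c}\frac{\mathcal G(-d/c)}{\sqrt c}\sum_{\substack{4\mid\ell\\k\equiv d\ell\,(c)}}\mathcal F(k,\ell,c),\qquad\mathcal F=\Big(\frac k\ell\Big)^{iU}e^{-iPF(s)}\mathcal V.
\]
Theorem \ref{thm:main} is now reduced to the bound
\begin{equation}\label{eq:target}
\Sigma\ll CUT^\eps.
\end{equation}

\section{Unfolding}

Let $\pi$ be the unitary representation of $G$ on $L^2(\mr)$ given by
\[
\pi(g)f(u)=|w_2|^{-1+iU}f(w_1/w_2),\qquad w=(u,1)g.
\]
For $v\in\mr^2$, let $X_v$ be the nilpotent matrix with $wX_v=-(v\wedge w)v$. Let $\varphi$ be a function with bounded derivatives, supported in the fixed compact range of $s$ from Lemma \ref{lem:I}. Define
\[
\cK_v=P^{1/2}\int\varphi(s)e^{-iPF(s)}\pi(1+\rho sX_v)\,ds.
\]
The operators $\pi(1+\rho sX_v)$ form a one-parameter unitary group, and $F''\asymp1$. The spectral theorem and the second derivative test therefore give
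\begin{equation}\label{eq:one}
\|\cK_v\|\ll1.
\end{equation}

Let $\mathcal U$ be a small fixed disc about $(1,0)$. Let $\chi$ be a fixed real cutoff which equals $1$ near $0$ and has small support. How small depends only on $\delta$ and on the range of $s$. For $v\in\mathcal U$ and small $u,u'$, put $x=v_1-uv_2$ and $x'=v_1-u'v_2$. The vector $(u,1)(1+\rho sX_v)$ equals $(x/x')(u',1)$, where $u'$ is determined by
\begin{equation}\label{eq:s}
u-u'=\rho sxx'.
\end{equation}
Since $|ds/du'|=1/(\rho x'^2)$, the kernel of $\cK_v$ is
\begin{equation}\label{eq:kernel}
\cK_v(u,u')=\frac{P^{1/2}}{\rho xx'}\,\varphi(s)e^{-iPF(s)}\Big(\frac x{x'}\Big)^{iU}.
\end{equation}

Let $\Lambda_0=4\mz\times\mz$, which is stable under $\Gamma$. Put
\[
\mathcal N(g)=\sup\Big\|\sum_{v\in\mathcal U\cap A_0^{-1}\Lambda_0g}\alpha_v\cK_v\chi\Big\|,
\]
where the supremum is over $|\alpha_v|\le1$ and over $\varphi$ in a suitable bounded family.

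\begin{lemma}\label{lem:unfold}
We have
\[
\Sigma\ll1+\frac{CUT^\eps}{P^{1/2}}\int_{g\in\Gamma\backslash G,\ Y(g)\ll W^2}\mathcal N(g)Y(g)^{1/2}\,dg.
\]
\end{lemma}
\begin{proof}
The group $\Gamma$ acts freely on the pairs $(w,w')\in\mathcal W^2$ with $w\wedge w'=c>0$. The orbits are represented by $w=(c,d)$, $w'=(0,1)$, with $d$ a reduced residue modulo $c$. For such a pair, $v\mapsto(k,\ell)=(v\wedge w,v\wedge w')$ is a bijection from $\Lambda_0$ to the pairs with $4\mid\ell$ and $k\equiv d\ell\pmod c$. Thus $\Sigma$ is a sum over the $\Gamma$-orbits of triples $(v,w,w')$.

Choose a smooth $\psi(v,u)\ge0$, compactly supported in the interior of $\mathcal U\times\{\chi=1\}$. Write $wg=y(u,1)$ and $w'g=y'(u',1)$. The matrix with rows $v/A_0$ and $A_0w/k$ lies in $G$. Hence $\int_G\psi(vg/A_0,u)\,dg$ is independent of $v$, $w$ and $A_0$, and we normalize it to be $1$. Insert this integral and fold it modulo $\Gamma$.

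Define $x,x'$ using the vector $vg/A_0$. Then $k=A_0yx$, $\ell=A_0y'x'$ and $c=yy'(u-u')$, so the variable $s$ of Lemma \ref{lem:I} satisfies \eqref{eq:s}. On the support we have $u'=u+O(\rho)$, $x,x'\asymp1$ and $y,y'\asymp W$. By Lemma \ref{lem:theta}(i),
\[
\Sigma=(1-i)\int_{\Gamma\backslash G}\sum_{v,w,w'}\overline{\kappa(w,g)}\kappa(w',g)\Big(\frac{yx}{y'x'}\Big)^{iU}e^{-iPF(s)}\,\psi\Big(\frac{vg}{A_0},u\Big)\mathcal V\Big(\frac{yx}W,\frac{y'x'}W,s\Big)dg.
\]

The function $xx'\psi\mathcal V$ has compact support and bounded derivatives in the variables $vg/A_0$, $u$, $y/W$, $y'/W$ and $s$. Separate the first four by Fourier inversion, truncating the frequencies at $T^\eps$ and inserting redundant cutoffs. By \eqref{eq:kernel}, the integrand is then a superposition, of bounded total mass, of expressions
\[
\frac\rho{P^{1/2}}\iint\sum_{v\in\mathcal U\cap A_0^{-1}\Lambda_0g}\alpha_v\,\chi(u)\cK_v(u,u')\chi(u')\,d\mu(u)\,\overline{d\mu'(u')}.
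\]
Both measures have the form $\sum_w\overline{\kappa(w,g)}\omega(y)y^{iU}\chi_1(u)\delta_u$. Here $\omega$ is as in Lemma \ref{lem:mass}, and $\chi_1$ is supported in $\{\chi=1\}$ with $\chi_1^{(n)}\ll T^{n\eps}$.

Each derivative of the kernel costs a factor $O(U)$. We may therefore replace $\mu$ and $\mu'$ by their projections to frequencies at most $T^\eps U$, with negligible error. To estimate the $L^2$ norm of such a projection, pair it with a band-limited function $f_0$ of norm $1$ and apply Lemma \ref{lem:mass} to $f=\chi_1f_0$. This gives the bound $T^\eps WU^{1/2}Y^{1/4}$. The lemma follows because $\rho W^2=C$.
\end{proof}

The next proposition is the main estimate of the paper. It is proved in Sections \ref{sec:phase} and \ref{sec:bound}.

\begin{proposition}\label{prop:main}
Let $1\le A\ll A_0$, and let $\Lambda$ be a lattice with both successive minima $\asymp1/A$. If $\mathcal L\subset\mathcal U$ lies in a translate of $\Lambda$ and $|\alpha_v|\le1$, then
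\[
\Big\|\sum_{v\in\mathcal L}\alpha_v\cK_v\chi\Big\|\ll T^\eps A^{4/3}P^{1/3}U^{-1/6}.
\]
\end{proposition}

\section{The behavior of $\cK_v^*\cK_{v'}$}\label{sec:phase}

For $p=(u,\zeta)$ consider the binary quadratic form
\[
\cQ_p(v)=x(\zeta x+v_2),\qquad x=v_1-uv_2,
\]
which has discriminant $1$. Let $\nabla$ be the gradient in $p$, and let a dot denote $\partial/\partial t$. For $\zeta\asymp1$ and small $u,t$, put
\[
Q=\cQ_p(1,t),\qquad\phi=2\sqrt\beta\,\nabla Q^{1/2}.
\]
The value of the discriminant gives $\partial_t^2Q^{1/2}=-\frac14Q^{-3/2}$. Hence
\begin{equation}\label{eq:phi}
\ddot\phi=\tfrac34Q^{-2}\phi,\qquad\phi\wedge\dot\phi=2\beta.
\end{equation}
For the second identity, the first shows that $\phi\wedge\dot\phi$ is independent of $t$. At $t=0$ it is computed from $Q=\zeta$ and $\dot Q=1-2u\zeta$. In particular, the direction of $\phi$ turns at a rate $\asymp1$ as $t$ varies.

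\begin{lemma}\label{lem:phase}
Let $v=m+j/2$ and $v'=m-j/2$ lie in $\mathcal U$. Write $m=a(1,t)$ and $\sigma=j_2-tj_1$. Up to an operator of negligible norm,
\[
\chi\cK_v^*\cK_{v'}=\Op(b\,e^{iP\cH}).
\]
Here $b$ has bounded derivatives and is supported in a fixed compact set $\Omega\subset\{\zeta>0\}$. The phase $\cH$ is real and smooth near $\Omega$, and
\begin{equation}\label{eq:expansion}
\nabla\cH=j_1\phi+\sigma\dot\phi+\beta_1\rho^2a^2\big(3j_1Q\phi+\sigma\,\partial_t(Q\phi)\big)+\rho E_0+\rho^3\sigma E_1+O(\rho^4|j|+|j|^3).
\end{equation}
The constant $\beta_1$ is $\asymp1$, the term $E_0=O(|j|^2)$ is independent of $a$, and $E_1=O(1)$. These bounds, and the error term, persist under differentiation in $a$, $t$ and $p$.
\end{lemma}
\begin{proof}
For $g$ near $1$ and $w=(u,1)g$, put $\Theta(g)=\log w_2+\zeta(w_1/w_2-u)$. Then $\pi(g)$ has symbol $w_2^{-1}e^{iU\Theta(g)}$, and the differential of $\Theta$ at $1$ sends $X_v$ to $-\cQ_p(v)$. The symbol of $\chi\cK_v^*\cK_{v'}$ is therefore
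\[
\chi(u)P\iint\overline{\varphi(s)}\varphi(s')w_2^{-1}e^{iP\Psi}\,ds\,ds',
\]
where
\[
\Psi=F(s)-F(s')+\rho^{-1}\Theta\big((1-\rho sX_v)(1+\rho s'X_{v'})\big).
\]
Up to an error $O(\rho(1+|\zeta|))$ in $C^\infty$, this phase is
\[
\big(\beta/s+s\cQ_p(v)\big)-\big(\beta/s'+s'\cQ_p(v')\big).
\]
Outside a fixed compact interval of positive $\zeta$ we have $|\partial_s\Psi|\gg1+|\zeta|$. That part of the symbol gives an operator of negligible Hilbert--Schmidt norm. On the remaining part there is a unique, nondegenerate critical point. Stationary phase gives $b\,e^{iP\cH}$, with $\cH$ the critical value.

We expand $\cH$ in powers of $j$. Write $\cQ=\cQ_p(m)=a^2Q$. At $j=0$ we have $\cH=0$, and the critical point is $s=s'=s_0$, where $F'(s_0)=-\cQ$. Put $f(\cQ)=F(s_0)+s_0\cQ$. Then $f'(\cQ)=s_0$, and \eqref{eq:F} gives
\[
f(\cQ)=2\sqrt{\beta\cQ}+\frac{4\pi^2}{3\sqrt\beta}\rho^2\cQ^{3/2}+O(\rho^4),\qquad s_0^2\cQ=\beta+O(\rho^2).
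\]
Let $\partial_j=j_1\partial_a+(\sigma/a)\partial_t$ be the derivative with respect to $m$ in the direction $j$. From the definition of $X_m$ one finds $[X_m,\partial_jX_m]=2(m\wedge j)X_m$. Hence
\[
(1-\rho s_0X_v)(1+\rho s_0X_{v'})=1-\rho s_0\,\partial_jX_m+\rho^2s_0^2(m\wedge j)X_m+O(|j|^2).
\]
The motion of the critical point does not affect the critical value to first order. So the part of $\cH$ that is linear in $j$ is
\[
\partial_jf(\cQ)-\rho s_0^2\cQ\,a\sigma.
\]
The second term is independent of $p$ up to $\rho^3\sigma$ times a smooth bounded function. The gradient of the first term gives the explicit terms of \eqref{eq:expansion}, with error $O(\rho^4|j|)$.

Now consider the part of $\cH$ that is quadratic in $j$. Replacing $F$ by $\beta/s$ changes it by $O(\rho^2|j|^2)$. After this replacement, regard $\cH$ as a smooth function of $(m,j,\rho)$. It is odd in $j$ at $\rho=0$. The substitution $(s,s')\mapsto(s/\lambda,s'/\lambda)$ also shows that
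\[
\cH(\lambda m,\lambda j,\rho/\lambda)=\lambda\cH(m,j,\rho).
\]
The quadratic part is therefore $\rho$ times a function homogeneous of degree $0$ in $m$, plus $O(\rho^2|j|^2)$. This gives $E_0$. Finally, $\rho^2|j|^2\le\rho^4|j|+|j|^3$.
\end{proof}

\section{Proof of Proposition \ref{prop:main}}\label{sec:bound}

\subsection{Differencing}
Fix a small $\eps_0>0$, take $\eps$ much smaller, and put
\[
J_0=T^{-\eps_0}(A^4U/P^2)^{1/3}.
\]
It suffices to prove the bound $T^{2\eps_0}A^2J_0^{-1/2}$. By \eqref{eq:one} we may assume $J_0\ge1$. Cover $\mathcal U$ by $O(A^2/J_0^2)$ disjoint squares of side $J_0/A$. By Cauchy's inequality over the squares, it is enough to show that
\begin{equation}\label{eq:diff}
\Big\|\sum_{v,v'\text{ in the same square}}\overline{\alpha_v}\alpha_{v'}\,\chi\cK_v^*\cK_{v'}\Big\|\ll T^{3\eps_0}A^2J_0.
\end{equation}

Index the terms by $m=(v+v')/2=a(1,t)$ and $n=A(v-v')$. Then $m$ lies in a translate of $\frac12\Lambda$. The vector $n$ lies in a lattice with minima $\asymp1$, and $|n|\ll J_0$. From now on put $\sigma=n_2-tn_1$. There are $O(T^{2\eps_0}A^2J_0)$ terms with $|n|\le T^{\eps_0}$ or $|\sigma|<1$, and \eqref{eq:one} disposes of them.

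Split the other terms according to $J\le|n|<2J$, $S\le|\sigma|<2S$, and the sign of $\sigma$. Thus $T^{\eps_0}\le J\ll J_0$ and $1\le S\ll J$. Put
\[
\nu=\frac{\rho J}A,\qquad D=U\nu^2,\qquad B=\max(D,A),\qquad h=\frac B{A^2}.
\]
By \eqref{eq:sizes} and the definition of $J_0$,
\begin{equation}\label{eq:par1}
J^2\ll D,\qquad DJ=o(A^2),\qquad A^2\ll U^{1/2}.
\end{equation}
Since $\nu=(D/U)^{1/2}$, these imply
\begin{equation}\label{eq:par2}
\rho J=o(1),\qquad\nu J\ll D^{-1/2}\ll J^{-1},\qquad hJ\ll1,\qquad hJ^3/A^2\ll J/D.
\end{equation}
Split the terms further into $O(1/h)$ strips $a_0\le a<a_0+h$, and call each resulting set of terms a \emph{class}. Let $\mathfrak s$ be the sum of the symbols $\overline{\alpha_v}\alpha_{v'}b\,e^{iP\cH}$ over one class. To prove \eqref{eq:diff} it suffices to show $\|\Op(\mathfrak s)\|\ll T^\eps BJ$.

The $p$-derivatives of $P\cH$ are $O(PJ/A)=O(U\nu)$. By Lemma \ref{lem:local}, we need only prove that for each $p_0$,
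\begin{equation}\label{eq:L2}
\nu^{-2}\int\omega_0\Big(\frac{p-p_0}\nu\Big)|\mathfrak s(p)|^2\,dp\ll T^\eps\frac{B^2J^2}D.
\end{equation}

\subsection{Orthogonality}
Put $\xi(m,n)=A\nabla\cH$ and $L_tn=n_1\phi+\sigma\dot\phi$. By \eqref{eq:phi}, the linear map $L_t$ and its inverse are bounded, and $\partial_tL_tn=\sigma\ddot\phi$. Lemma \ref{lem:phase} gives
\begin{equation}\label{eq:xi}
\xi=L_tn+O(E),\qquad E=\rho^2J+J^3/A^2=o(1),
\end{equation}
where the error may be differentiated in $a$, $t$ and $p$. It also gives
\begin{equation}\label{eq:transverse}
\phi\wedge\partial_a\xi=4\beta\beta_1aQ\rho^2\sigma+o(\rho^2S)+O(J^3/A^2).
\end{equation}

For fixed $n$, the conditions on $\sigma$ define an interval of $t$. On that interval $\partial_t\xi$ has length $\asymp S$ and makes an angle $o(1/S)$ with $\pm\phi$, the sign being fixed. In particular,
\begin{equation}\label{eq:speed}
|\xi(a(1,t),n)-\xi(a(1,t'),n)|\asymp S|t-t'|.
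\end{equation}
By \eqref{eq:par2} and \eqref{eq:xi}, changing $a$ to $a'$ within the strip changes $\xi$ by $O(\rho^2J|a-a'|+J/D)$.

Take two terms $(m,n)$ and $(m',n')$ of the class. All $p$-derivatives of $\xi(m,n)-\xi(m',n')$ are $O(\mathcal E)$, where
\[
\mathcal E=\begin{cases}J,&n\ne n',\\S|t-t'|+\rho^2J|a-a'|+J/D,&n=n'.\end{cases}
\]
From now on evaluate everything at $p_0$. Call the two terms \emph{linked} if
\begin{equation}\label{eq:linked}
|\xi(m,n)-\xi(m',n')|\le T^\eps(J/D+\nu\mathcal E).
\end{equation}
In the variable $(p-p_0)/\nu$, the gradient of $P\cH$ is $(D/J)\xi$. Integration by parts therefore shows that pairs which are not linked contribute negligibly to \eqref{eq:L2}.

\subsection{Linked terms with the same $n$}
Put
\[
h_1=\min\Big(h,\frac J{S\rho^2D}\Big),\qquad\lambda_1=\frac J{SD}.
\]

\begin{lemma}\label{lem:same}
For each term $(m,n)$ there is a number $\tau=t+O(\rho^2J/S)$ with the following property. If $(m',n)$ is linked to $(m,n)$, then $z=m'-m$ satisfies
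\[
|z_1|\ll T^\eps h_1,\qquad|z_2-\tau z_1|\ll T^\eps\lambda_1.
\]
\end{lemma}
\begin{proof}
Put $x=a'-a$ and $y=t'-t$. Write $\xi(m',n)-\xi(m,n)=V_1+V_2$, where $V_1$ comes from changing $a$ first and $V_2$ from then changing $t$. We have $|V_1|\ll\rho^2J|x|+J/D$ and $|V_2|\asymp S|y|$. Since $T^\eps\nu J=o(1)$, \eqref{eq:linked} implies
\begin{equation}\label{eq:same}
S|y|\ll\rho^2J|x|+T^\eps J/D,\qquad|V_1+V_2|\ll T^\eps J/D+o(\rho^2|x|).
\end{equation}

Suppose that $\rho^2S|x|\ge T^{2\eps}J/D$, with the $\eps$ of \eqref{eq:same}. Then $|y|\ll\rho^2J|x|/S$. Since $|x|\le h$, \eqref{eq:par2} gives $J^3/A^2=o(\rho^2S)$, and so $E\ll\rho^2J$. By \eqref{eq:transverse},
\[
|\phi(t)\wedge V_1|\asymp\rho^2S|x|.
\]
On the other hand, \eqref{eq:phi} and \eqref{eq:xi} give
\[
\phi(t)\wedge V_2\ll Sy^2+E|y|\ll\rho^4J^2|x|=o(\rho^2S|x|).
\]
This contradicts \eqref{eq:same}. Hence $|z_1|=|x|\ll T^\eps h_1$, and $|V_1+V_2|\ll T^\eps J/D$.

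It now follows from \eqref{eq:par1}, \eqref{eq:par2} and \eqref{eq:same} that
\[
\rho^2x^2\ll T^\eps\frac{hJ}{SD}\ll\frac{T^\eps}D,\qquad y^2\ll(\rho J)^2\rho^2x^2+\frac{T^\eps J^2}{D^2}\ll\frac{T^\eps}D.
\]
The remainder in the first-order Taylor expansion of $\xi$ at $m$ is thus $O(Jy^2+Ex^2)=O(T^\eps J/D)$. Consequently $y\,\partial_t\xi+x\,\partial_a\xi\ll T^\eps J/D$. Taking the scalar product with $\partial_t\xi$ gives
\[
y=\vartheta x+O(T^\eps\lambda_1),
\]
where $\vartheta\ll E/S$ depends only on $(m,n)$. If $J^3/A^2\ge\rho^2J$, then $\vartheta x\ll\lambda_1$ and we may replace $\vartheta$ by $0$. So we may assume $\vartheta\ll\rho^2J/S$. Finally, $\vartheta x^2\ll T^\eps\lambda_1$, and therefore
\[
z_2-tz_1=a'y=a\vartheta x+O(T^\eps\lambda_1).
\]
Take $\tau=t+a\vartheta$.
\end{proof}

\subsection{Linked terms with different $n$}
Put $\xi_n(t)=\xi(a_0(1,t),n)$. Any two linked terms satisfy
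\begin{equation}\label{eq:tube}
|\xi_n(t)-\xi_{n'}(t')|\ll T^\eps\varrho,\qquad\varrho:=J(\nu+1/D+\rho^2h)\ll1/J.
\end{equation}
Partition the range of $t$ into intervals $\mathcal I$ of length $c_0/J$, where $c_0$ is a small constant. Subdivide these into intervals $I$ of length $\asymp\lambda:=\varrho/S$. The \emph{packet} $(n,I)$ is the set of terms of the class with this $n$ and with $t\in I$. Two packets are linked if they contain linked terms. By \eqref{eq:speed} and \eqref{eq:tube}, for each $n'$ a given packet is linked to $O(T^\eps)$ packets $(n',I')$.

\begin{lemma}\label{lem:cross}
Fix $n$ and $\mathcal I$. There are $O(T^\eps S)$ pairs $(I,n')$, with $I\subset\mathcal I$ and $n'\ne n$, such that $(n,I)$ is linked to some packet $(n',I')$.
\end{lemma}
\begin{proof}
Consider a solution of \eqref{eq:tube}. By \eqref{eq:xi}, $L_tn-L_{t'}n'=o(1)$. In particular $n_1\phi(t)-n_1'\phi(t')\ll S$. Taking the wedge with $\phi(t')$ and using $J\ll|n_1|+S$, we get $|t-t'|\ll S/J$. It follows that $(L_t-L_{t'})n\ll S|t-t'|$, and hence
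\[
1\ll|n-n'|\ll S|t-t'|.
\]
We may therefore fix the sign of $t'-t$ and suppose that $|t'-t|\asymp\vartheta$, where $\vartheta$ takes dyadic values with $1/S\ll\vartheta\ll S/J$. If $c_0$ is small enough, $t'$ is at distance $\asymp\vartheta$ from $\mathcal I$.

Fix $t_0\in\mathcal I$. The lattice point $n'$ lies within $O(1)$ of the curve
\[
\tau\mapsto\widetilde n(\tau)=L_\tau^{-1}L_{t_0}n,\qquad|\tau-t_0|\ll\vartheta.
\]
On this curve $\widetilde n=n+O(J\vartheta)$, so its speed is $O(|\widetilde n_2-\tau\widetilde n_1|)=O(S)$. There are thus $O(S\vartheta)$ choices of $n'$.

Now fix $n'$, and take two solutions $(t_1,t_1')$ and $(t_2,t_2')$. The chords $\xi_n(t_2)-\xi_n(t_1)$ and $\xi_{n'}(t_2')-\xi_{n'}(t_1')$ differ by $O(T^\eps\varrho)$. The tangents of both curves follow $\phi$ to within an angle $o(1/S)=o(\vartheta)$. By \eqref{eq:phi}, the two chords therefore lie on lines meeting at an angle $\gg\vartheta$. The first chord has length $\asymp S|t_2-t_1|$, so
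\[
|t_2-t_1|\ll T^\eps\frac{\varrho}{S\vartheta}=T^\eps\frac\lambda\vartheta.
\]
This leaves $O(T^\eps/\vartheta)$ intervals $I$. Multiply the two counts and sum over $\vartheta$.
\end{proof}

\subsection{Counting}
Let $\mathcal P(n,I)$ be the number of linked pairs of terms inside the packet $(n,I)$. Expand the square in \eqref{eq:L2} into products of two packets, and apply $2|F_1F_2|\le|F_1|^2+|F_2|^2$ to each linked product. For each $\mathcal I$ only $O(SJ)$ vectors $n$ occur. By Lemma \ref{lem:cross}, the left side of \eqref{eq:L2} is $\ll T^\eps(\Sigma_1+\Sigma_2)$ plus a negligible error, where
\[
\Sigma_1=\sum_{n,I}\mathcal P(n,I),\qquad\Sigma_2=S^2J\sum_{\mathcal I}\ \max_{n,\ I\subset\mathcal I}\mathcal P(n,I).
\]

We apply Lemma \ref{lem:lattice} to $\frac12\Lambda$, suppressing factors $T^\eps$. The number of points $m$ in the strip with $|t-\tau|\le\lambda'$ is at most $r(h,O(\lambda');\tau)$. By Lemma \ref{lem:same}, the number of terms with the same $n$ that are linked to $(m,n)$ is at most $r(h_1,\lambda_1;\tau)$, for some $\tau=t+O(\rho^2J/S)$. If $h'\le h$ and $\lambda'\gg1/D$, then $B\ge\max(D,A)$ shows that the bound of Lemma \ref{lem:lattice} simplifies to
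\begin{equation}\label{eq:meansq}
\ell\sum_kr(h',\lambda';\tau_k)^2\ll(\lambda'B+\ell^{1/2}h'A)^2.
\end{equation}

For $\Sigma_1$, partition the range of $t$ into intervals of length $\ell=(J/S)(1/D+\rho^2)$. Each $m$ occurs with $O(SJ)$ vectors $n$. By Cauchy's inequality and \eqref{eq:meansq},
\[
\Sigma_1\ll\frac{SJ}\ell\,(\ell B+\ell^{1/2}hA)(\lambda_1B+\ell^{1/2}h_1A).
\]
The first bracket is $O(\ell B)$, because $\ell\gg A^{-2}$. The second is $O(\lambda_1B)$, because
\[
\ell h_1^2A^2\le\frac JS\Big(\frac{h^2}D+\frac{hJ}{SD}\Big)A^2\ll\frac{J^2B}{S^2D}\le\lambda_1^2B^2.
\]
Hence $\Sigma_1\ll SJ\lambda_1B^2=B^2J^2/D$.

For $\Sigma_2$ take $\ell=c_0/J$. This is allowed since $\rho^2J/S\ll1/J$. We obtain
\[
\Sigma_2\ll S^2J^2\Big(\lambda B+\frac{hA}{J^{1/2}}\Big)\Big(\lambda_1B+\frac{h_1A}{J^{1/2}}\Big)
=B^2J^2\Big(\nu J+\frac JD+\frac S{AJ^{1/2}}+\rho^2Jh\Big)\Big(\frac JD+\frac{Sh_1}{AJ^{1/2}h}\Big).
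\]
By \eqref{eq:par1} and \eqref{eq:par2}, every term in the last two brackets other than $\rho^2Jh$ is $O(D^{-1/2})$. For that term, the definition of $h_1$ gives
\[
\rho^2Jh\Big(\frac JD+\frac{Sh_1}{AJ^{1/2}h}\Big)\le\frac1D\Big(\rho^2J^2h+\frac{J^{3/2}}A\Big)\ll\frac1D.
\]
Thus $\Sigma_2\ll B^2J^2/D$ as well. This proves \eqref{eq:L2}, and with it Proposition \ref{prop:main}. \qed

\section{Completion of the proof of Theorem \ref{thm:main}}

We claim that, with $Y=Y(g)$,
\begin{equation}\label{eq:N}
\mathcal N(g)\ll T^\eps(PY)^{1/2}.
\end{equation}
If $Y\ge A_0^2$, then $\mz^2g$ has $O(A_0Y^{1/2})$ nonzero points of length $O(A_0)$. In this case \eqref{eq:N} follows from \eqref{eq:one} and \eqref{eq:sizes}.

Suppose that $Y<A_0^2$. Let $e_1,e_2$ be a reduced basis of $\mz^2g$, with $e_1$ shortest. The vectors $4\lceil Y\rceil e_1$ and $4e_2$ span a sublattice of $\Lambda_0g$ of index $O(Y)$, with both minima $\asymp Y^{1/2}$. Apply Proposition \ref{prop:main} to each of its cosets, with $A=A_0Y^{-1/2}$. By \eqref{eq:sizes},
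\[
\mathcal N(g)\ll T^\eps Y^{1/3}A_0^{4/3}P^{1/3}U^{-1/6}\ll T^\eps Y^{1/3}P^{1/2}.
\]
This proves \eqref{eq:N}.

Inserting \eqref{eq:N} into Lemma \ref{lem:unfold} gives
\[
\Sigma\ll CUT^\eps\int_{Y(g)\ll W^2}Y(g)\,dg\ll CUT^\eps,
\]
because each dyadic range of $Y$ contributes $O(1)$ to the integral. This is \eqref{eq:target}. By \eqref{eq:KY}, the bound \eqref{eq:goal} holds for $\Delta\ge U^{3/7}T^{-1/7+\eta}$. Since $\eta$ is arbitrary, Theorem \ref{thm:main} follows. \qed

\end{document}
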